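\documentclass[final]{siamltex}
\usepackage{amsmath,amssymb}
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\Op}{\mathrm{Op}_h}

\title{OBSERVABILITY AND UNIQUE CONTINUATION BY NOISE FOR STOCHASTIC SCHR\"{O}DINGER EQUATIONS AND THEIR APPLICATIONS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a multiplicative noise whose coefficient varies in space gives the Schr\"odinger equation observability and uniqueness properties that hold for every bounded adapted potential, even a nonlocal one. If the level sets of the noise coefficient have measure zero, the boundary observability estimate holds in any time under the geometric control condition. The internal estimate holds from any open set on Anosov surfaces and, for generic noise, on tori. For a generic real noise coefficient, a solution that vanishes almost surely on one open set at one instant vanishes identically. Without noise, these statements are false in this class of potentials. The proofs rest on a change of measure that turns the noise into a bilinear control. We apply the results to state observation and to global stabilization of semilinear equations.
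\end{abstract}

\begin{keywords}
stochastic Schr\"odinger equation, observability estimate, geometric control condition, unique continuation property, regularization by noise
\end{keywords}

\begin{AMS}
93B07, 35B60, 60H15, 35Q41
\end{AMS}

\section{Introduction and Main Results}

Fix $T>0$ and a bounded domain $G\subset\R^n$ with $C^\infty$ boundary $\Gamma$. Let $\Gamma_0$ be a nonempty open subset of $\Gamma$, and write $Q=(0,T)\times G$ and $\Sigma=(0,T)\times\Gamma$.

We work on a filtered probability space $(\Omega,\cF,\{\cF_t\}_{t\ge0},P)$ that satisfies the usual conditions and carries a real $\{\cF_t\}$-Brownian motion $B$. For a separable Hilbert space $H$, the space $L^2_\cF(0,T;H)$ consists of the square integrable, progressively measurable $H$-valued processes. The space $H_T$ consists of the continuous adapted processes $y$ with $\E\sup_t|y(t)|_H^2<\infty$.

The equation under study is
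\begin{equation}\label{sys}
\left\{
\begin{array}{ll}
i\,dy+\Delta y\,dt=(Vy+f)\,dt+(ay+g)\,dB(t)&\mbox{in }Q,\\
y=0&\mbox{on }\Sigma,\\
y(0)=y_0&\mbox{in }G.
\end{array}\right.
\end{equation}
The state space $H$ is $H_0^1(G)$ or $L^2(G)$, and the data are $y_0\in L^2(\Omega,\cF_0,P;H)$ and $f,g\in L^2_\cF(0,T;H)$. The noise coefficient $a=a(x)$ is a deterministic complex function, in $W^{1,\infty}(G)$ if $H=H^1_0(G)$ and in $L^\infty(G)$ if $H=L^2(G)$. A real $a$ describes a fluctuating potential, and an imaginary $a$ describes a continuous measurement \cite{BG}. The potential $V$ is any strongly progressively measurable process of bounded operators on $H$ with
\begin{equation}\label{V}
\|V(t)\|\le r\quad\mbox{for a.e. }t,\ P\mbox{-a.s.},
\end{equation}
where $r$ is a constant. The main example is multiplication by a bounded adapted process with values in $W^{1,\infty}(G)$, respectively $L^\infty(G)$. No regularity in time is assumed.

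\begin{definition}
A solution of \eqref{sys} is a process $y\in H_T$ that satisfies \eqref{sys} in the mild sense, relative to the unitary group $e^{it\Delta}$ on $H$.
\end{definition}

There is exactly one solution, and mild and weak solutions coincide \cite{DZ}.

L\"u \cite{Lu} proved a boundary observability estimate for stochastic Schr\"odinger equations when $\Gamma_0=\{x\in\Gamma:(x-x_0)\cdot\nu(x)>0\}$, where $x_0\notin\overline G$ and $\nu$ is the outward normal. He deduced unique continuation from a neighborhood of this set. The last section of \cite{Lu} asks whether the much less restrictive results for time independent deterministic equations, such as Lebeau's theorem \cite{Leb}, extend to the stochastic equation. It also notes that this was unknown even without noise once the coefficients depend on time. We give a positive answer for \eqref{sys} when the noise coefficient is nondegenerate.

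Our assumption on $\Gamma_0$ is that it observes the wave equation in some time $T_0$:
\begin{equation}\label{wave}
|\nabla w(0)|_{L^2(G)}^2+|w_t(0)|^2_{L^2(G)}\le C\int_0^{T_0}\!\!\int_{\Gamma_0}\Big|\frac{\partial w}{\partial\nu}\Big|^2d\Gamma\,dt
\end{equation}
for all finite energy solutions of $w_{tt}=\Delta w$ that vanish on $\Gamma$. By \cite{BLR}, this holds under the geometric control condition: $\Gamma$ has no contact of infinite order with its tangents, and every generalized ray meets $\Gamma_0$ at a nondiffractive point in time less than $T_0$. It also holds for the set used in \cite{Lu}; see \cite{Kom}. Our assumption on the noise is that
\begin{equation}\label{level}
\{x: a(x)=c\}\ \mbox{has measure zero for every }c\in\mathbb C.
\end{equation}
For instance, $a=\e x_1$ is allowed for any complex $\e\neq0$.

\begin{theorem}\label{th1}
Let $H=H^1_0(G)$, and assume \eqref{V}--\eqref{level}. There is a constant $C=C(T,G,\Gamma_0,a,r)$ such that every solution of \eqref{sys} satisfies
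\[
|y_0|_{L^2(\Omega;H_0^1(G))}\le C\Big(\Big|\frac{\partial y}{\partial\nu}\Big|_{L^2_\cF(0,T;L^2(\Gamma_0))}+|f|_{L^2_\cF(0,T;H^1_0(G))}+|g|_{L^2_\cF(0,T;H^1_0(G))}\Big).
\]
\end{theorem}

\begin{remark}\label{sharp}
The estimate is produced by the noise. Suppose that $a$ equals a constant $c$ on a ball, and take $\psi\in C_c^\infty$ supported there with $|\psi|_H=1$. Then $y=e^{-icB(t)+c^2t/2}\psi$ solves \eqref{sys} with $V=\langle\cdot,\psi\rangle_H\Delta\psi$ and $f=g=0$, and $y$ vanishes outside the ball. Thus, for real analytic $a$, the conclusion of Theorem \ref{th1} holds for all $r$ if and only if $a$ is not constant.
\end{remark}

For internal observation we allow $G$ to be replaced by a compact connected Riemannian manifold $M$, with the Dirichlet condition if $\partial M\ne\emptyset$. For an open set $\omega\subset M$, consider the following resolvent condition: there are $C_0$, $\lambda_0$ and a function $\e(\lambda)\to0$, as $\lambda\to\infty$, such that
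\begin{equation}\label{resint}
|\f|_{L^2(M)}\le\e(\lambda)|(\Delta+\lambda)\f|_{L^2(M)}+C_0|\f|_{L^2(\omega)},\qquad\lambda\ge\lambda_0,\ \f\in H^2\cap H^1_0 .
\end{equation}
It holds with $\e(\lambda)=C\lambda^{-1/2}$ when $\omega$ satisfies the geometric control condition \cite{BLR,Mil}. On a closed surface with Anosov geodesic flow it holds for every $\omega\neq\emptyset$, with $\e(\lambda)=C\lambda^{-1/2}\log\lambda$ \cite[Theorem 2]{DJN}.

We also treat the torus $\T^n=\R^n/2\pi\Z^n$, where \eqref{resint} fails in general. A subspace $E\subset\R^n$ is called rational if it is spanned by vectors of $\Z^n$. We then put $a_E(x)=\sum_{k\in E\cap\Z^n}\hat a(k)e^{ik\cdot x}$.

\begin{theorem}\label{th2}
Let $H=L^2(M)$, let $\omega\subset M$ be open and nonempty, and assume \eqref{V} and one of the following:

{\rm(a)} \eqref{level} and \eqref{resint} hold;

{\rm(b)} $M=\T^n$, $a\in C^\infty(\T^n;\R)$, and $a_E$ satisfies \eqref{level} for every rational $E\ne\{0\}$.

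\noindent Then there is $C=C(T,M,\omega,a,r)$ such that every solution of \eqref{sys} satisfies
\[
|y_0|_{L^2(\Omega;L^2(M))}\le C\big(|y|_{L^2_\cF(0,T;L^2(\omega))}+|f|_{L^2_\cF(0,T;L^2(M))}+|g|_{L^2_\cF(0,T;L^2(M))}\big).
\]
\end{theorem}

Condition (b) holds for every real analytic $a$ with no vanishing Fourier coefficient, for example $a=\prod_j(2-\cos x_j)^{-1}$.

Unique continuation needs no condition on the observation set. For $a\in C^\infty(\overline G;\R)$, let $\cG$ be the smallest real vector space that contains $a$ and is closed under $(\phi,\psi)\mapsto\nabla\phi\cdot\nabla\psi$. We assume that
\begin{equation}\label{rank}
\mathrm{span}\{\nabla\phi(x):\phi\in\cG\}=\R^n\quad\mbox{for a.e. }x\in G.
\end{equation}

\begin{theorem}\label{th3}
Let $H=L^2(G)$ and $f=g=0$, and assume \eqref{V} and \eqref{rank}. Suppose that a solution of \eqref{sys} satisfies one of the following, $P$-a.s.:

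{\rm(i)} $y(T)=0$ in a given nonempty open set $\omega\subset G$;

{\rm(ii)} $\partial y/\partial\nu=0$ on $(T_1,T)\times\Gamma_0$, for a given $T_1\in[0,T)$.

\noindent Then $y=0$ in $Q$, $P$-a.s.
\end{theorem}

Here $\Gamma_0$ is arbitrary. The weak formulation gives $\int_{T_1}^ty\,ds\in H^2(G)\cap H^1_0(G)$, and (ii) means that the normal derivative of this integral vanishes on $\Gamma_0$ for all $t\in(T_1,T)$. Case (i) has no deterministic counterpart, even for $V=0$, because $e^{iT\Delta}$ is onto.

\begin{remark}
Condition \eqref{rank} is generic. Put $\phi_1=a$ and $\phi_{k+1}=\nabla a\cdot\nabla\phi_k$. For $a=\sum_jjx_j^2$ we have $\phi_k=4^{k-1}\sum_jj^kx_j^2$, so $\det(\nabla\phi_1,\dots,\nabla\phi_n)$ is a nonzero multiple of $x_1\cdots x_n$. For $a=a_0+\e\sum_jjx_j^2$, with any smooth real $a_0$, the determinant is a polynomial in $\e$ with this leading coefficient. By Fubini's theorem, \eqref{rank} holds for almost every $\e$.
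\end{remark}

Deterministic observability theory has two branches. Carleman estimates allow time dependent potentials but need a convex weight \cite{BP,LTZ}. Microlocal methods reach the geometric control condition \cite{Leb}, tori \cite{AM,BBZ} and Anosov surfaces \cite{DJN}. They handle low frequencies by reducing to eigenfunctions, so they need a time independent potential. Unique continuation from an arbitrary open set is known when the potential is Gevrey of order $2$ in time \cite{FLL}, and local uniqueness can fail for smooth potentials \cite{LZ}. An adapted potential has in general no such regularity. This is why the stochastic theory has relied on Carleman estimates \cite{Lu,LuZh}.

The closest result that we know is due to Liao and L\"u \cite{LL}. They show by a Carleman estimate that a nonvanishing noise coefficient restores unique continuation across characteristic surfaces for wave equations. By Remark \ref{sharp}, nonvanishing is not the relevant property here. What matters is the variation of $a$ in space.

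Our proofs use no Carleman estimate. Girsanov's theorem lets the noise act as a bilinear control $u(t)a(x)$ of any size. If the control acts for a very short time, a bounded potential cannot compensate for it. Under \eqref{level}, one impulse sends any state to high frequencies, where it is observed. Under \eqref{rank}, a sequence of impulses carries part of the state into any open set.

Several ingredients come from elsewhere. The change of measure is the one behind the support theorem \cite{SV}. Short strong impulses are a standard tool in bilinear quantum control \cite{BPo,DN}. The RAGE theorem is used to reach high frequencies in the theory of enhanced dissipation \cite{CKRZ,CHV}. The use of resolvent estimates follows \cite{BZ,Mil}, and the induction over rational subspaces follows \cite{AM}.

Section 2 sets up a common framework, and Section 3 proves the steering estimate on which everything rests. Section 4 proves Theorems \ref{th1} and \ref{th2}(a). Section 5 treats the torus, and Section 6 proves Theorem \ref{th3}. Section 7 contains two applications, and Section 8 discusses limitations and open problems.

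\section{Some preliminaries}

Write $|\cdot|$ for the norm of $H$, with $|\f|=|\nabla\f|_{L^2}$ when $H=H^1_0(G)$. Let $A$ be the self-adjoint realization of $-\Delta$ in $H$, and put
\[
S(t)=e^{-itA},\qquad N\f=-ia\f,\qquad|\f|_-=|(1+A)^{-1/2}\f|.
\]
The operator $(1+A)^{-1/2}$ is compact and $|\f|_-\le|\f|$. For $H=H^1_0(G)$, the norm $|\cdot|_-$ is equivalent to the $L^2$ norm. We write $\E_s=\E(\cdot\,|\cF_s)$.

We call $y\in H_T$ an \emph{$r$-solution} if it is a mild solution of
\begin{equation}\label{abs}
dy=(-iAy+F)\,dt+Ny\,dB
\end{equation}
for some progressively measurable $F$ with $|F(t)|\le r|y(t)|$. Solutions of \eqref{sys} with $f=g=0$ are $r$-solutions.

\begin{proposition}\label{energy}
For every $r$-solution and $0\le s\le t\le T$,
\begin{gather}
e^{-2rT}|y(s)|^2\le\E_s|y(t)|^2\le C|y(s)|^2,\label{en1}\\
\E_s|y(t)-S(t-s)y(s)|^2\le C(t-s)|y(s)|^2,\label{en2}
\end{gather}
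where $C$ depends only on $T$, $r$ and $\|N\|$.
\end{proposition}

\begin{proof}
By It\^o's formula for $S(-t)y(t)$, the drift of $|y|^2$ is $2\,\mathrm{Re}\langle F,y\rangle+|Ny|^2$. It lies between $-2r|y|^2$ and $(2r+\|N\|^2)|y|^2$, which gives \eqref{en1}. The mild formula and It\^o's isometry then give \eqref{en2}.
\end{proof}

The observation operator $\cO:D(A)\to Y$ is $\cO\f=\partial_\nu\f|_{\Gamma_0}$ with $Y=L^2(\Gamma_0)$ in Theorem \ref{th1}. It is $\cO\f=\f|_\omega$ with $Y=L^2(\omega)$ in Theorem \ref{th2}.

\begin{proposition}\label{hyp}
In both cases there is $C_0$ such that
\begin{equation}\label{adm}
\int_0^t|\cO S(\sigma)\f|_Y^2\,d\sigma\le C_0\big(t|\f|^2+|\f|\,|\f|_-\big),\qquad t>0,\ \f\in D(A).
\end{equation}
Under the assumptions of Theorem \ref{th1} or Theorem \ref{th2}{\rm(a)}, there are $\lambda_0$ and a function $\e(\lambda)\to0$ such that
\begin{equation}\label{res}
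|\f|\le\e(\lambda)|(A-\lambda)\f|+C_0|\cO\f|_Y,\qquad\lambda\ge\lambda_0,\ \f\in D(A).
\end{equation}
\end{proposition}

\begin{proof}
Only the boundary case needs an argument. Let $z=S(\cdot)\f$, and let $X$ be a smooth vector field equal to $\nu$ on $\Gamma$. The Rellich identity \cite{Mac} expresses $\int_0^t\!\int_\Gamma|\partial_\nu z|^2$ through two kinds of terms. The first are the values of $\mathrm{Im}\int_Gz\,X\cdot\nabla\bar z\,dx$ at times $0$ and $t$. The second is the integral over $(0,t)\times G$ of a bounded quadratic form in $(z,\nabla z)$. Since $S$ preserves the $L^2$ and $H^1_0$ norms, \eqref{adm} follows.

For \eqref{res}, let $\lambda=\mu^2$ with $\mu>0$. The function $w(t)=e^{it\sqrt A}\f$ solves the wave equation, and
\[
w(t)-e^{it\mu}\f=i\int_0^te^{is\mu}e^{i(t-s)\sqrt A}(\sqrt A-\mu)\f\,ds .
\]
The reverse of inequality \eqref{wave} always holds \cite{Kom}. So the normal derivative of the right side has norm at most $C|(\sqrt A-\mu)\f|\le C\mu^{-1}|(A-\lambda)\f|$ in $L^2(0,T_0;Y)$. Now apply \eqref{wave} to $w$.
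\end{proof}

By \eqref{adm}, the maps $\Psi_\sigma\f=1_{(\sigma,T)}\cO S(\cdot-\sigma)\f$ extend to uniformly bounded operators from $H$ to $L^2(0,T;Y)$. If $y$ is a mild solution of $dy=(-iAy+F)dt+\Xi\,dB$, its observation on $(s,T)$ is
\begin{equation}\label{trace}
\cO y=\Psi_sy(s)+\int_s^T\Psi_\sigma F(\sigma)\,d\sigma+\int_s^T\Psi_\sigma\Xi(\sigma)\,dB(\sigma).
\end{equation}
This is the hidden regularity of the normal derivative, as in \cite{Lu}.

\begin{definition}
A closed cone $\cK\subset H$ is \emph{observed in time $t$} if there is $c>0$ such that, for every $r$-solution and every $s\in[0,T-t]$,
\[
\E_s\int_s^{s+t}|\cO y|_Y^2\,d\sigma\ge c|y(s)|^2\quad\mbox{a.s. on }\{y(s)\in\cK\}.
\]
\end{definition}

Theorems \ref{th1} and \ref{th2} follow once we know that $H$ is observed in time $T$. Indeed, split $y=y^1+y^2$, where $y^1$ solves \eqref{sys} with data $(y_0,0,0)$ and $y^2$ with data $(0,f,g)$. Then $y^1$ is an $r$-solution. By Gronwall's inequality and \eqref{trace}, the norm of $\cO y^2$ is bounded by the norms of $f$ and $g$.

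We shall use the RAGE theorem in the following form \cite[Theorem XI.115]{RS}. If $b$ is a bounded self-adjoint operator without eigenvalues and $J$ is compact, then
\begin{equation}\label{rage}
\lim_{R\to\infty}\ \sup_{|\f|=1}\ \frac1R\int_0^R|Je^{-iKb}\f|^2\,dK=0 .
\end{equation}

\section{A Steering Estimate for Stochastic Schr\"odinger Equations}

A \emph{control of duration $\tau$} is a real step function $u$ on $[0,\tau]$, where $0<\tau\le\min(1,T)$. Let $U_u(t,\sigma)$ be the propagator of
\[
z'=-iAz+u(t)Nz,
\]
and put $U_u=U_u(\tau,0)$. We say that $u$ has \emph{gain at most $m$} if $\|U_u(t,\sigma)\|\le m$ for all $\sigma\le t$. When $H=L^2$ and $a$ is real, the propagator is unitary, so every control has gain $1$.

The \emph{impulse} $u\equiv K/\tau$ has gain at most $e^{|K|\|N\|}$, whatever its duration. For this control $U_u=W(K,\tau):=e^{-i\tau A+KN}$. The Dyson series and dominated convergence show that
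\begin{equation}\label{imp}
W(K,\tau)\to e^{KN}\quad\mbox{strongly as }\tau\to0 .
\end{equation}

\begin{theorem}\label{steer}
For each $m\ge1$ there is $L(m)>0$, depending only on $m$, $r$ and $\|N\|$, with the following property. For every control $u$ of duration $\tau$ and gain at most $m$, every $r$-solution and every $s\in[0,T-\tau]$,
\[
P\Big(|y(s+\tau)-U_uy(s)|\le L(m)\sqrt\tau\,|y(s)|\ \Big|\ \cF_s\Big)\ge\frac14\exp\Big(-\int_0^\tau u^2dt\Big).
\]
\end{theorem}

The size of $u$ affects the probability, but it affects the error only through the gain.

\begin{proof}
We may take $s=0$. Put
\[
Z=\exp\Big(\int_0^\tau u\,dB-\frac12\int_0^\tau u^2dt\Big),\qquad d\widetilde P=Z\,dP .
\]
The measures $\widetilde P$ and $P$ agree on $\cF_0$, and $\widetilde B=B-\int_0^\cdot u\,dt$ is a $\widetilde P$-Brownian motion on $[0,\tau]$. Substituting $dB=d\widetilde B+u\,dt$ in \eqref{abs} gives
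\begin{equation}\label{duh}
y(t)=U_u(t,0)y(0)+\int_0^tU_u(t,\sigma)F\,d\sigma+\int_0^tU_u(t,\sigma)Ny\,d\widetilde B(\sigma).
\end{equation}
Let $\tau_k=\inf\{t:|y(t)|\ge k\}$ and $e_k(t)=\widetilde\E_0(1_{\{t<\tau_k\}}|y(t)|^2)$. Then $e_k\le k^2$, and \eqref{duh} yields
\[
e_k(t)\le3m^2|y(0)|^2+3m^2(r^2+\|N\|^2)\int_0^te_k(\sigma)\,d\sigma .
\]
Apply Gronwall's inequality and let $k\to\infty$. This gives $\widetilde\E_0|y(t)|^2\le C|y(0)|^2$, with $C=C(m,r,\|N\|)$. Returning to \eqref{duh}, we obtain
\[
\widetilde\E_0|y(\tau)-U_uy(0)|^2\le\tfrac12L(m)^2\tau|y(0)|^2
\]
for a suitable $L(m)$. Let $D$ be the event in the statement. By the Chebyshev and Cauchy--Schwarz inequalities,
\[
\tfrac12\le\widetilde P(D|\cF_0)=\E_0(Z1_D)\le(\E_0Z^2)^{1/2}P(D|\cF_0)^{1/2}.
\]
Since $\E_0Z^2=\exp(\int_0^\tau u^2dt)$, the result follows.
\end{proof}

\begin{corollary}\label{pull}
Let $\cK$ be observed in time $t$, and let $\cK'$ be a closed cone. Let $u_1,\dots,u_p$ be controls of durations $\tau_j\le t'$ and gains at most $m_j$, where $t+t'\le T$. Put $\rho_j=L(m_j)\sqrt{\tau_j}$. Assume that for every unit vector $\f\in\cK'$ there is $j$ such that
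\begin{equation}\label{ball}
|U_{u_j}\f|\ge2\rho_j\quad\mbox{and}\quad\{\psi:|\psi-U_{u_j}\f|\le\rho_j\}\subset\cK .
\end{equation}
Then $\cK'$ is observed in time $t+t'$.
\end{corollary}

\begin{proof}
Let $D_j\in\cF_s$ be the event that $y(s)\ne0$ and that $y(s)/|y(s)|$ satisfies \eqref{ball}. These events cover $\{y(s)\in\cK'\setminus\{0\}\}$. On $D_j$, Theorem \ref{steer} shows that
\[
y(s+\tau_j)\in\cK\quad\mbox{and}\quad|y(s+\tau_j)|\ge\rho_j|y(s)|
\]
with conditional probability at least $p_j=\frac14\exp(-\int u_j^2dt)$. Now use the estimate for $\cK$ at the starting time $s+\tau_j$. On $D_j$ it gives
\[
\E_s\int_s^{s+t+t'}|\cO y|_Y^2d\sigma\ge c\,\E_s\big(1_{\{y(s+\tau_j)\in\cK\}}|y(s+\tau_j)|^2\big)\ge c\,p_j\rho_j^2|y(s)|^2 .
\]
Take the minimum of these finitely many constants.
\end{proof}

\section{Proof of Theorems \ref{th1} and \ref{th2}(a)}

We first show that states of high frequency are observed, whatever the noise.

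\begin{lemma}\label{high}
Assume \eqref{adm} and \eqref{res}. There is $\delta>0$ such that the cone $\cK=\{\f:|\f|_-\le\delta|\f|\}$ is observed in time $T/2$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} We claim that there is $c_0>0$, independent of $t\in(0,1]$, such that
\begin{equation}\label{free}
\int_0^t|\cO S(\sigma)\f|^2_Yd\sigma\ge c_0t|\f|^2-C_t|\f|_-^2 .
\end{equation}
By density we may take $\f\in D(A)$. Fix a nonzero $\chi\in C_c^\infty(0,1)$ with $0\le\chi\le1$. Put
\[
v(\sigma)=\chi(\sigma/t)S(\sigma)\f,\qquad w(\sigma)=t^{-1}\chi'(\sigma/t)S(\sigma)\f .
\]
With $\hat v(\lambda)=\int e^{i\lambda\sigma}v\,d\sigma$, we have $(A-\lambda)\hat v=-i\hat w$.

Given $\eta>0$, choose $\lambda_1\ge\lambda_0$ such that $\e(\lambda)\le\eta$ for $\lambda\ge\lambda_1$. Let $\Pi$ be the spectral projection of $A$ on $[0,\lambda_1+1/\eta]$. We use \eqref{res} for $\lambda\ge\lambda_1$ and the spectral theorem for $\lambda<\lambda_1$. This gives
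\[
|\hat v(\lambda)|\le\eta|\hat w(\lambda)|+C_0|\cO\hat v(\lambda)|_Y+|\Pi\hat v(\lambda)|,\qquad\lambda\in\R .
\]
By Plancherel's theorem,
\[
t|\chi|_{L^2}^2|\f|^2\le3\eta^2t^{-1}|\chi'|_{L^2}^2|\f|^2+3C_0^2\int_0^t|\cO S(\sigma)\f|_Y^2d\sigma+3t|\Pi\f|^2 .
\]
Taking for $\eta$ a small fixed multiple of $t$ proves \eqref{free}.

\textbf{Step 2.} Let $t\le\min(1,T/2)$, and work on the event that $\f=y(s)$ lies in $\cK$. Let $I_1$ and $I_2$ be the two integrals in \eqref{trace}, with $\Xi=Ny$, viewed in $L^2(s,s+t;Y)$. By \eqref{adm} and \eqref{en1}, $\E_s|I_1|^2\le Ct^2|\f|^2$. By It\^o's isometry and \eqref{adm},
\[
\E_s|I_2|^2\le C_0\,\E_s\int_s^{s+t}\big(t|Ny|^2+|Ny|\,|Ny|_-\big)d\sigma .
\]
The operator $(1+A)^{-1/2}N$ is compact. Hence, for each $\theta>0$, there is $C_\theta$ with $|N\psi|_-\le\theta|\psi|+C_\theta|\psi|_-$ for all $\psi$. Moreover \eqref{en2} gives $\E_s|y(\sigma)|_-^2\le C(\delta^2+t)|\f|^2$ for $\sigma\in[s,s+t]$. Combining these bounds with \eqref{free}, we get
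\[
\E_s\int_s^{s+t}|\cO y|_Y^2d\sigma\ge\Big[\frac{c_0t}2-C_t\delta^2-Ct\big(t+\theta+C_\theta(\delta+\sqrt t)\big)\Big]|\f|^2 .
\]
Choose first $\theta$, then $t$, and then $\delta$, small enough. The bracket is then at least $c_0t/4$.
\end{proof}

Next we show that an impulse sends any given state to high frequencies.

\begin{lemma}\label{escape}
Assume \eqref{level}. For every nonzero $\f\in H$,
\[
\inf_{K>0}\ |e^{KN}\f|_-\big/|e^{KN}\f|=0 .
\]
\end{lemma}

\begin{proof}
Put $\f_K=e^{KN}\f/|e^{KN}\f|_{L^2}$. It is enough to show that $\f_K\to0$ weakly in $L^2$ along some sequence. Indeed, if $H=L^2$, then $|\f_K|_-\to0$ along this sequence by compactness. If $H=H^1_0$, then $|\f_K|_-$ is bounded, while $|\f_K|\to\infty$ by Rellich's theorem.

Write $a=\alpha+i\beta$ with $\alpha,\beta$ real, so that $e^{KN}=e^{K\beta-iK\alpha}$. Let $\beta_*$ be the essential supremum of $\beta$ on $\{\f\ne0\}$, and let $D=\{\f\neq0,\ \beta=\beta_*\}$. For each $\eta>0$, the $L^2$ norm of $\f_K$ on $\{\beta\le\beta_*-\eta\}$ tends to zero as $K\to\infty$.

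If $D$ is null, the measure of $\{\f\ne0,\ \beta>\beta_*-\eta\}$ tends to zero with $\eta$. Hence $\f_K\to0$ weakly.

If $D$ is not null, dominated convergence gives
\[
\f_K-e^{-iK\alpha}1_D\f/|1_D\f|_{L^2}\to0\quad\mbox{in }L^2 .
\]
By \eqref{level}, multiplication by $\alpha$ has no eigenvalue on $L^2(D)$. Apply \eqref{rage} with an injective compact $J$. It gives a sequence $K\to\infty$ along which $e^{-iK\alpha}1_D\f\to0$ weakly.
\end{proof}

{\em Proof of Theorems \ref{th1} and \ref{th2}{\rm(a)}}. Take $\delta$ and $\cK$ from Lemma \ref{high}, and put $\cK'=\{|\f|_-\ge\delta|\f|\}$. The set
\[
\mathcal B=\{\f:|\f|\le1,\ |\f|_-\ge\delta\}
\]
is weakly compact and contains the unit vectors of $\cK'$.

Let $\f\in\mathcal B$. By Lemma \ref{escape}, there is $K$ with $|e^{KN}\f|_-<\delta|e^{KN}\f|$. Keep $K$ fixed, and put $W=W(K,\tau)$ and $\rho=L(e^{K\|N\|})\sqrt\tau$. By \eqref{imp}, we can choose $\tau\le\min(1,T/2)$ so small that
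\begin{equation}\label{open}
|W\f|_-+(1+2\delta)\rho<\delta|W\f| .
\end{equation}
As functions of $\f\in\mathcal B$, the left side is weakly continuous and the right side is weakly lower semicontinuous. So \eqref{open} holds, with the same $(K,\tau)$, on a weak neighborhood of $\f$ in $\mathcal B$. By compactness there are finitely many impulses such that each $\f\in\mathcal B$ satisfies \eqref{open} for one of them.

Inequality \eqref{open} implies $|W\f|\ge2\rho$. It also implies that every $\psi$ with $|\psi-W\f|\le\rho$ satisfies
\[
|\psi|_-\le|W\f|_-+\rho\le\delta(|W\f|-\rho)\le\delta|\psi| .
\]
Thus \eqref{ball} holds, and $\cK'$ is observed in time $T$ by Corollary \ref{pull}. Since $H=\cK\cup\cK'$, the space $H$ is observed in time $T$. \endproof

\section{Proof of Theorem \ref{th2}(b)}

On the torus, high frequency is not enough, because the component of the frequency in a rational direction may stay bounded. We remove these resonances one dimension at a time.

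For a rational subspace $E$, let $\pi_E$ be the orthogonal projection on $E$. A \emph{slab of rank $d$} is a set
\[
Z(E,R)=\{\xi\in\Z^n:|\pi_E\xi|\le R\},\qquad\dim E=d .
\]
Write $e_\xi=e^{i\xi\cdot x}$, and let $\Pi_Z$ be the projection on the closed span of $\{e_\xi:\xi\in Z\}$. We prove the following statement for $d=0,\dots,n$.

\medskip
\noindent$(\mathrm P_d)$ {\em For every $t\in(0,T]$ there are $\delta>0$ and a finite union $Z$ of slabs of rank $d+1$ such that $\{\f:|\Pi_Z\f|\le\delta|\f|\}$ is observed in time $t$.}
\medskip

There are no slabs of rank $n+1$, so $(\mathrm P_n)$ says that $H$ is observed.

\textbf{Step 1.} We prove $(\mathrm P_0)$. Choose a real trigonometric polynomial $q\le1_\omega$ with mean value $q_0>0$. Let $Z$ be the union of the slabs $Z(\R k,R)$ over the $k\ne0$ with $\hat q(k)\neq0$, where $R\ge\max|k|^2$. For these $k$ and for $\xi\notin Z$ we have $|2k\cdot\xi+|k|^2|\ge R$, and so
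\[
\Big|\int_0^te^{i\sigma(|\xi+k|^2-|\xi|^2)}d\sigma\Big|\le\frac2R .
\]
If $|\Pi_Z\f|\le\delta|\f|$, expansion in Fourier series therefore gives
\[
\int_0^t|\cO S(\sigma)\f|_Y^2d\sigma\ge\int_0^t\langle qS(\sigma)\f,S(\sigma)\f\rangle d\sigma\ge(q_0t-Ct\delta-C/R)|\f|^2 .
\]
By \eqref{en2}, on the event that $\f=y(s)$ lies in this cone,
\[
\E_s\int_s^{s+t}|\cO y|^2_Yd\sigma\ge\Big(\frac{q_0t}2-Ct\delta-\frac CR-Ct^2\Big)|\f|^2 .
\]
Decrease $t$ if necessary, and take $\delta$ small and $R$ large. This proves $(\mathrm P_0)$.

Now let $1\le d\le n$, and assume $(\mathrm P_{d-1})$. Applied with time $t/2$, it provides $\delta$ and $Z$. Enlarging $Z$ only shrinks the cone, so we may write $Z=\bigcup_{j=1}^JZ(E_j,R)$ with $\dim E_j=d$. Put
\[
\Pi_j=\Pi_{Z(E_j,R)},\qquad a_j=a_{E_j},\qquad A_je_\xi=|\pi_{E_j}\xi|^2e_\xi .
\]
Fix $\eta\in(0,1/2)$ with $(5\sqrt J+1)\eta\le\delta(1-\eta)$.

\textbf{Step 2.} We claim that there is a finite set $\mathbb K\subset\R$ with the following property. For every unit vector $\f$ there is $K\in\mathbb K$ such that
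\begin{equation}\label{t1}
|\Pi_je^{-iKa_j}\f|\le\eta,\qquad j=1,\dots,J .
\end{equation}
Fix $j$, and decompose $H$ according to the cosets $\xi_0+\Lambda$ of $\Lambda=E_j\cap\Z^n$. Both $a_j$ and $\Pi_j$ preserve each summand. Since $\Lambda$ is a lattice in $E_j$, we can choose all the representatives with $|\pi_{E_j}\xi_0|\le R_0$.

Multiplication by $e_{-\xi_0}$ identifies each summand with the closed span of $\{e_k:k\in\Lambda\}$, and it commutes with $a_j$. It transforms $\Pi_j$ into a projection dominated by the finite rank projection on $\{k\in\Lambda:|k|\le R+R_0\}$, which does not depend on the coset. By assumption $a_j$ has no eigenvalue. So \eqref{rage} gives
\[
\lim_{K_0\to\infty}\ \sup_{|\f|=1}\ \frac1{K_0}\int_0^{K_0}\sum_{j=1}^J|\Pi_je^{-iKa_j}\f|^2dK=0 .
\]
Fix $K_0$ so that the supremum is at most $\eta^2/4$. The maps $K\mapsto e^{-iKa_j}$ are norm continuous, so a fine enough grid in $[0,K_0]$ can be taken as $\mathbb K$.

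\textbf{Step 3.} We choose the duration of the impulses. Since $a_j$ is smooth, the operators $A_je^{iKa_j}\Pi_j$ are bounded, uniformly for bounded $K$. Taking adjoints and using Duhamel's formula, we get
\[
\big\|\Pi_j\big(e^{-i\tau A_j-iKa_j}-e^{-iKa_j}\big)\big\|\le C\tau,\qquad K\in\mathbb K .
\]
Fix $\tau\le\min(1,t/2)$ with $C\tau\le\eta$ and $\rho:=L(1)\sqrt\tau\le\eta$. The operator $A-A_j$ commutes with $A_j$, $a_j$ and $\Pi_j$. Hence \eqref{t1} implies
\begin{equation}\label{t2}
|\Pi_je^{-i\tau A-iKa_j}\f|\le2\eta,\qquad j=1,\dots,J .
\end{equation}

\textbf{Step 4.} We claim that there is a finite union $Z'$ of slabs of rank $d+1$ such that
\begin{equation}\label{t3}
\big\|\Pi_j\big(W(K,\tau)-e^{-i\tau A-iKa_j}\big)(1-\Pi_{Z'})\big\|\le\eta,\qquad K\in\mathbb K,\ j\le J .
\end{equation}
The Dyson series reads
\[
W(K,\tau)=e^{-i\tau A}\sum_{p\ge0}\Big(\frac{-iK}\tau\Big)^p\sum_{k_1,\dots,k_p\in\Z^n}\hat a(k_1)\cdots\hat a(k_p)\,T_{k_1\dots k_p}.
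\]
Here $T_{k_1\dots k_p}e_\xi=m_{k_1\dots k_p}(\xi)\,e_{\xi+k_1+\dots+k_p}$, with
\[
m_{k_1\dots k_p}(\xi)=\int_{0<s_1<\dots<s_p<\tau}\exp\Big(i\sum_{l=1}^ps_l(2k_l\cdot\xi+c_l)\Big)ds
\]
and real numbers $c_l$ that do not depend on $\xi$. Since $\|T_{k_1\dots k_p}\|\le\tau^p/p!$ and $\sum|\hat a(k)|<\infty$, the series converges absolutely in operator norm.

The difference in \eqref{t3} is the sum of the terms in which some $k_l$ lies outside $E_j$. If $d=n$ there are none. Otherwise it is enough to make each of finitely many such terms small.

The operator $\Pi_jT_{k_1\dots k_p}$ is a weighted shift. It vanishes on $e_\xi$ unless $\xi\in Z(E_j,R+|k_1+\dots+k_p|)$. By the Riemann--Lebesgue lemma, its weight is as small as we wish when $|k_l\cdot\xi|$ exceeds a suitable $R'$. The remaining $\xi$ have both $\pi_{E_j}\xi$ and $k_l\cdot\xi$ bounded. They lie in a slab $Z(E_j+\R k_l,R'')$, which has rank $d+1$. The union of these finitely many slabs is the required $Z'$.

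\textbf{Step 5.} Let $|\f|=1$ and $|\Pi_{Z'}\f|\le\eta$, and choose $K$ as in Step 2. By \eqref{t2} and \eqref{t3}, $|\Pi_jW(K,\tau)\f|\le5\eta$ for all $j$. Also $|W(K,\tau)\f|=1\ge2\rho$. If $|\psi-W(K,\tau)\f|\le\rho$, then
\[
|\Pi_Z\psi|\le(5\sqrt J+1)\eta\le\delta(1-\eta)\le\delta|\psi| .
\]
By Corollary \ref{pull}, the cone $\{|\Pi_{Z'}\f|\le\eta|\f|\}$ is observed in time $t$. This is $(\mathrm P_d)$. \endproof

\section{Proof of Theorem \ref{th3}}

We prove the theorem for all $r$-solutions. In case (i) we use the spanning condition \eqref{rank} only for a.e. $x\in G\setminus\omega$. Let $G_0$ be the open set on which the gradients of the functions in $\cG$ span $\R^n$. Then $G_1=G_0\cup\omega$ has full measure in $G$.

\textbf{Step 1.} We introduce a classical control system on $G\times\R^n$, with two kinds of moves.

A \emph{kick} is a map $\kappa_c(x,\xi)=(x,\xi-c\nabla a(x))$ with $c\in\R$.

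A \emph{flight} $\Phi_s$, $s\ge0$, follows the billiard trajectory $\dot x=2\xi$ with specular reflection at $\Gamma$. It is allowed if the trajectory meets $\Gamma$ finitely many times, always transversally, and ends in $G$. This is an open condition, and $\Phi_s$ is smooth where it holds. For each $s$, the map $\Phi_s$ is defined almost everywhere, is invertible up to null sets, and preserves $|\xi|$ and Lebesgue measure \cite[Chapter 6]{CFS}.

Let $\cR$ be the open set of points from which $\omega\times\R^n$ can be reached by finitely many moves. We claim that $\cR$ has full measure.

Clearly $\kappa_c(\cR)=\cR$ and $\Phi_s^{-1}(\cR)\subset\cR$. The sets $\Phi_s^{-1}(\cR)$ and $\cR$ have the same finite measure in each region $\{|\xi|\le R\}$, so they agree up to a null set. Therefore the distribution $1_\cR$ on $G\times\R^n$ is annihilated by the Hamiltonian vector fields of $p=|\xi|^2$ and of $a$. It is then annihilated by the Lie algebra $\mathfrak g$ that they generate. For functions $\phi$ and $\psi$ of $x$,
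\[
\{p,\phi\}=2\xi\cdot\nabla\phi,\qquad\{\{p,\phi\},\psi\}=2\nabla\phi\cdot\nabla\psi .
\]
Hence, for every $\phi\in\cG$, the algebra $\mathfrak g$ contains
\begin{equation}\label{fields}
\nabla\phi\cdot\partial_\xi\qquad\mbox{and}\qquad\nabla\phi\cdot\partial_x-(\nabla^2\phi\,\xi)\cdot\partial_\xi .
\end{equation}
The first family shows that $1_\cR$ does not depend on $\xi$ over $G_0$. It equals $1$ over $\omega$. Thus $1_\cR(x,\xi)=\chi(x)$ almost everywhere, for some function $\chi$. The equation $\xi\cdot\partial_x1_\cR=0$ now gives $\nabla\chi=0$ in $G$. Since $G$ is connected, $\chi=1$, and the claim follows.

\textbf{Step 2.} We show that $(x_0,0)\in\cR$ for every $x_0\in G_1$. This is clear for $x_0\in\omega$. For $x_0\in G_0$, the fields \eqref{fields} span the whole tangent space at $(x_0,0)$.

We use Krener's theorem \cite[Theorem 8.1]{AS}. It states that if a family of smooth vector fields is bracket generating near a point, then the set reached from this point along their forward flows has nonempty interior. Apply it in a small neighborhood of $(x_0,0)$ to the Hamiltonian fields of $p$, $a$ and $-a$. Their forward flows there are flights and kicks. By Step 1 the reachable set meets $\cR$, and so $(x_0,0)\in\cR$.

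\textbf{Step 3.} We quantize these moves. Associate $e^{-ica/h}$ with $\kappa_c$, and $S(hs)$ with $\Phi_s$. For $b\in C_c^\infty(G\times\R^n)$, let $\Op(b)$ be a semiclassical quantization whose kernel is supported in a small neighborhood of the diagonal over the spatial support of $b$.

We use the following standard form of the propagation of singularities. Let $\Theta$ be a kick, or a flight that is allowed on the support of $b$, and let $\Theta_h$ be the associated unitary operator. If $b'\in C_c^\infty(G\times\R^n)$ equals $1$ near $\Theta(\mathrm{supp}\,b)$, then
\begin{equation}\label{prop}
\|(1-\Op(b'))\,\Theta_h\,\Op(b)\|\to0\quad\mbox{as }h\to0 .
\end{equation}
For kicks and interior flights this follows from Egorov's theorem \cite{Zw}. For flights with transversal reflections see \cite{Ral} and \cite[Appendix A]{DyZ}.

Let $x_0\in G_1$, and take moves $\Theta^1,\dots,\Theta^k$ that carry $(x_0,0)$ into $\omega\times\R^n$. Choose cutoffs $b_k,\dots,b_0$ in this order, each equal to $1$ near the corresponding point of the trajectory. We take $b_k$ supported in $\omega\times\R^n$. We take the support of $b_{j-1}$ so small that \eqref{prop} applies to $(\Theta^j,b_{j-1},b_j)$.

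There is a ball $D\subset G$ around $x_0$ such that $b_0=1$ near $\overline D\times\{0\}$. For $\psi\in C_c^\infty(D)$ we have $\Op(b_0)\psi\to\psi$ in $L^2$. Applying \eqref{prop} $k$ times gives
\[
|\Theta_h^k\cdots\Theta_h^1\psi|_{L^2(G\setminus\omega)}\to0\quad\mbox{as }h\to0 .
\]
The factors $S(hs)$ correspond to the control $u=0$, and their total duration is $O(h)$. For fixed $h$, \eqref{imp} lets us approximate each factor $e^{-ica/h}$ by an impulse of arbitrarily short duration. Consequently there are controls $u_l$, of durations $\tau_l\to0$, such that
\begin{equation}\label{into}
\eta_l:=|U_{u_l}\psi|_{L^2(G\setminus\omega)}\to0 .
\end{equation}

\textbf{Step 4.} Assume (i), and put $s_l=T-\tau_l$. Since $a$ is real, all controls have gain $1$. By Theorem \ref{steer}, the inequality
\[
|y(T)-U_{u_l}y(s_l)|\le L(1)\sqrt{\tau_l}\,|y(s_l)|
\]
has positive conditional probability given $\cF_{s_l}$. Since $y(T)=0$ in $\omega$ almost surely, the same is true of
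\[
|U_{u_l}y(s_l)|_{L^2(\omega)}\le L(1)\sqrt{\tau_l}\,|y(s_l)| .
\]
This last event belongs to $\cF_{s_l}$, so it holds almost surely. By unitarity and \eqref{into},
\[
|\langle y(s_l),\psi\rangle|=|\langle U_{u_l}y(s_l),U_{u_l}\psi\rangle|\le\big(L(1)\sqrt{\tau_l}\,|\psi|+\eta_l\big)|y(s_l)| .
\]
Let $l\to\infty$. The paths of $y$ are continuous, so $\langle y(T),\psi\rangle=0$ almost surely.

Countably many of the balls $D$ cover $G_1$, and $G_1$ has full measure. Hence $y(T)=0$ almost surely. The lower bound in \eqref{en1} then gives $y=0$ on $[0,T]$.

\textbf{Step 5.} Assume (ii). Pushing a small part of $\Gamma_0$ outward, we obtain a smooth bounded domain $\widetilde G\supset G$ such that $\Gamma\cap\widetilde G\subset\Gamma_0$ and $\omega=\widetilde G\setminus\overline G$ is nonempty. Extend $a$ to a smooth real function on the closure of $\widetilde G$, and extend $y$ and $F$ by zero.

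The function $\int_{T_1}^ty\,ds$ lies in $H^2(G)\cap H_0^1(G)$ and has zero Cauchy data on $\Gamma_0$. So its extension lies in $H_0^1(\widetilde G)$, and the Laplacian of the extension is the extension of its Laplacian. Thus the extended process is an $r$-solution in $L^2(\widetilde G)$ on $[T_1,T]$.

This process vanishes in $\omega$, and the spanning condition holds almost everywhere in $\widetilde G\setminus\omega$. By Step 4, $y(T)=0$. We conclude again by \eqref{en1}. \endproof

\section{Two applications}

Our estimates are uniform over all $r$-solutions, so they apply to nonlinear equations. In this section $H=L^2$. We first consider the state observation problem for
\begin{equation}\label{semi}
i\,dz+\Delta z\,dt=F_1(t,z)\,dt+az\,dB(t),
\end{equation}
with the Dirichlet condition. The map $F_1:[0,T]\times\Omega\times H\to H$ is progressively measurable and Lipschitz in its last argument with constant $r$, and $F_1(\cdot,0)\in L^2_\cF(0,T;H)$. Any Lipschitz function of $z(x)$ that vanishes at $0$ is an example.

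\begin{theorem}
Let $z,\hat z\in H_T$ solve \eqref{semi}. Under the assumptions of Theorem \ref{th2},
\[
\sup_{0\le t\le T}\E|z(t)-\hat z(t)|^2\le C\,\E\int_0^T\!\!\int_\omega|z-\hat z|^2dx\,dt .
\]
Under \eqref{rank}, $z=\hat z$ as soon as $z(T)=\hat z(T)$ almost surely on some nonempty open subset of $G$. The same conclusion holds if the normal derivatives agree almost surely on $(T_1,T)\times\Gamma_0$, for some $\Gamma_0$ and some $T_1<T$.
\end{theorem}

\begin{proof}
The difference $z-\hat z$ is an $r$-solution. Apply the results of Sections 4--6 and \eqref{en1}.
\end{proof}

The second application is stabilization by a localized damping. Let $a$ be real, and consider
\begin{equation}\label{damp}
i\,dz+\Delta z\,dt=\big(q(|z|^2)-i\gamma(x)\big)z\,dt+az\circ dB(t),\qquad t\ge0 .
\end{equation}
The noise is in the Stratonovich sense. The function $q$ is real and bounded, and $\zeta\mapsto q(|\zeta|^2)\zeta$ is Lipschitz on $\mathbb C$, as for a saturable nonlinearity. The damping $\gamma$ is bounded and nonnegative, and $\gamma\ge\gamma_0>0$ on $\omega$. For deterministic nonlinear equations, unique continuation is a well-known obstacle to stabilization; see \cite{DGL}, where it is taken as an assumption. Here the noise supplies it.

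\begin{theorem}
Under assumption {\rm(a)} or {\rm(b)} of Theorem \ref{th2}, there are $C,c>0$ such that every solution of \eqref{damp} satisfies
\[
\E|z(t)|^2\le Ce^{-ct}\,\E|z(0)|^2,\qquad t\ge0 .
\]
Moreover $e^{ct/2}|z(t)|^2\to0$ almost surely. The constants do not depend on the size of the data.
\end{theorem}

\begin{proof}
In It\^o form, $z$ solves \eqref{abs} with $F=(-iq(|z|^2)-\gamma-a^2/2)z$. So it is an $r$-solution on each interval $[k,k+1]$, with $r$ independent of $z$ and $k$. It\^o's formula gives $d|z|^2=-2\langle\gamma z,z\rangle dt$. Since $H$ is observed in time $1$,
\[
\E|z(k)|^2-\E|z(k+1)|^2\ge2\gamma_0\,\E\int_k^{k+1}\!\!\int_\omega|z|^2dx\,dt\ge c_1\E|z(k)|^2 .
\]
This gives the exponential decay in mean square. It follows that $\sum_ke^{ck/2}|z(k)|^2$ has finite expectation. As $|z(t)|$ is nonincreasing, the almost sure statement follows.
\end{proof}

\section{Further comments and open problems}

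We close with the limits of the results and some questions that they leave open.

\begin{itemize}

\item {\bf The role of rare events}

In our class of potentials, the theorems cannot be made pathwise. Let $a$ be smooth and real, and let $\psi\in C_c^\infty(G)$ be nonzero and vanish on $\omega$. The process $y=e^{-iaB(t)}\psi$ solves \eqref{abs} with $|F|\le C(1+B(t)^2)|y|$. Continue it with $F=0$ after the first time that $|B|=1$. This gives an $r$-solution that vanishes on $(0,T)\times\omega$ with positive probability. The same example, without stopping, shows that the bound \eqref{V} cannot be replaced by moment bounds. We do not know whether pathwise unique continuation holds when $V$ is a multiplication operator.

\item {\bf The condition on the noise in Theorem \ref{th3}}

Condition \eqref{level} alone does not give unique continuation from arbitrary open sets. On a planar annulus take $a=|x|^2$, a radial solution $w$ with $V=0$, and a smooth nonzero function $\chi$ of the angle that vanishes on an arc. Then $\chi w$ solves \eqref{abs} with $F=-i|x|^{-2}\chi''w$. It is an $r$-solution that vanishes on a sector. It would be interesting to find the exact condition on $a$, and to extend Theorem \ref{th3} to complex $a$.

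\item {\bf First order terms and random noise coefficients}

The equation in \cite{Lu} also contains a term $a_1\cdot\nabla y$, and its noise coefficient may be random or degenerate. These cases are not covered here, so Theorem \ref{th1} does not contain the theorem of \cite{Lu}. A first order term is not a small perturbation on the time scale on which a ray crosses $G$. Lemma \ref{high} would therefore need a microlocal proof. A random noise coefficient can react to the change of measure, and then an impulse need not act as $e^{KN}$.

\item {\bf The size of the constants}

Our constants come from compactness and are not explicit, whereas \cite{Lu} gives an explicit dependence on the coefficients. When $|\nabla a|$ is bounded below, it is natural to ask for their sharp dependence on $T$, on $r$ and on the intensity of the noise.

\end{itemize}

\end{document}
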